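# Equivalence and regularity of unambiguous linear grammars are decidable in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that equivalence of unambiguous linear context-free grammars is decidable, and that it is decidable whether such a grammar generates a regular language. Both algorithms run in deterministic polynomial time. More generally, they decide whether a linear grammar with rational weights defines the zero series, or a rational series. The regularity test resembles the loop-pumping method of Diekert, Kopecki and Mitrana for hairpin completions, but applies to all unambiguous linear languages.

## 1. Introduction

A context-free grammar is *linear* if every right-hand side contains at most one nonterminal. Equivalence and regularity are undecidable for linear grammars. We study both problems under the promise that the grammars are unambiguous.

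### Previous results

*Equivalence.* Equivalence of unambiguous context-free grammars is a long-standing open problem. So is the more general *multiplicity equivalence* problem, which asks whether every word has equally many derivations in two grammars [2, 5, 13]. The closest positive results are these.

- Equality with a given regular language is decidable [15].
- Equivalence is decidable for deterministic pushdown automata [16]. The finite-turn case is due to Valiant [19], and lies in coNP for a fixed number of turns [17].
- If a special letter marks the point where a linear derivation ends, the problem reduces to multiplicity equivalence of two-tape automata (see [2, §V]). Harju and Karhumäki proved this decidable [10]. It was later placed in randomized [21] and deterministic [1] polynomial time.

The marker is a real restriction. The grammars $A\to\varepsilon\mid a\mid aAa$ and $A\to\varepsilon\mid aA$ are equivalent, but their marked versions are not.

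*Regularity.* Regularity is decidable for deterministic pushdown automata [18], in doubly exponential time [20]. Polynomial time suffices for the marked linear languages defined by deterministic two-tape automata [3]. It also suffices for hairpin completions of regular languages, which are particular unambiguous linear languages [7]; that problem is NL-complete [6].

To my knowledge, neither problem was known to be decidable for unambiguous linear grammars.

### New results

A weighted linear grammar defines a series $f:\Sigma^*\to\mathbb Q$, where $f(w)$ is the total weight of the derivations of $w$. Its *residuals* are the series $\partial_wf:v\mapsto f(wv)$. Its *rank* is the dimension of their span, and $f$ is *rational* if its rank is finite. Let $g=|\Sigma|$, and let $n$ be the number of nonterminals in the normal form (1) below.

**Theorem A.** *One can decide in deterministic polynomial time whether $f=0$. If $f\ne0$, a shortest word with $f(w)\neq0$ has length less than $(n+1)^3$ and can be found in polynomial time. Hence multiplicity equivalence of linear grammars and equivalence of unambiguous linear grammars are in P.*

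**Theorem B.** *One can decide in deterministic polynomial time whether $f$ is rational. If it is, its rank is at most $(2gn)^{O(n)}$. If it is not, the algorithm returns words $x,u$ such that the residuals $\partial_{xu^j}f$, $j\ge0$, span an infinite-dimensional space. Hence regularity of unambiguous linear grammars is in P.*

Section 7 gives further consequences. The problems for nonlinear grammars are not settled here.

### Method

Diekert, Kopecki and Mitrana [7] describe a hairpin completion by a finite mechanism that reads a word from both ends. They then pump a single loop on one side only. Regularity forces a checkable condition for each of polynomially many loops, and these conditions together imply regularity.

Our regularity test has a similar outline. Section 5 gives the condition attached to a loop, and Section 6 finds polynomially many loops that suffice. The mirror symmetry of hairpins is not available here. We treat the right side of a derivation as a scalar in a skew field. The use of skew fields comes from [10]. The main additional point is to account for derivations that end inside the prefix already read.

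## 2. Preliminaries

### Series and linear systems

Let $S=\mathbb Q\langle\!\langle\Sigma\rangle\!\rangle$ be the ring of series in noncommuting letters. The order $\operatorname{ord}f$ is the least length of a word with $f(w)\ne0$. We extend $\partial_w$ linearly to polynomials $\lambda\in\mathbb Q\langle\Sigma\rangle$. Then
$$\partial_{\lambda\mu}=\partial_\mu\partial_\lambda,\qquad \partial_a(fh)=(\partial_af)h+f(\varepsilon)\,\partial_ah .$$

The rational series form a subring $\mathcal R$ closed under residuals. A language is regular exactly when its characteristic series is rational. Indeed, a $0/1$ series of rank $\rho$ has at most $2^\rho$ residuals, because $\rho$ suitable coefficients determine an element of their span.

A *linear system* of dimension $n$ consists of a row $c\in\mathbb Q^n$, a column $e\in\mathbb Q^n$ and matrices $L_a,R_a\in M_n(\mathbb Q)$. It defines $f=ye$, where the row $y\in S^n$ is the unique solution of
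$$y=c+\sum_a a\,yL_a+yR,\qquad R=\sum_aR_a\,a. \tag{1}$$
Equivalently, $y(\varepsilon)=c$, and for $w=aw'=w^-b$ with $a,b\in\Sigma$,
$$y(w)=y(w')L_a+y(w^-)R_b. \tag{2}$$

We assume that grammars have no cycle of unit rules $A\to B$. This is automatic for an unambiguous grammar without useless nonterminals. A weighted linear grammar is then converted to (1) in polynomial time. Splitting long rules gives (1) with an extra term $yU$, where $U$ is nilpotent. Moving this term to the left and multiplying by $(1-U)^{-1}$ removes it. An unambiguous grammar with all weights $1$ defines the characteristic series of its language.

**Lemma 1.** *Given systems for $f$ and $f'$, and a polynomial $\lambda$ as a list of terms, one can compute systems for $f-f'$ and $\partial_\lambda f$ in polynomial time.*

*Proof.* For the difference, take a direct sum. For $w=aw'=w^-b$, equation (1) gives
$$\partial_wy=(\partial_{w'}y)L_a+(\partial_wy)R+y(w^-)R_b. \tag{3}$$
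Thus the rows $\partial_wy$, for the suffixes $w$ of the words in $\lambda$, satisfy a system with acyclic unit rules. Its constants are computed by (2). ∎

### The free skew field

We use two published results. A *linear matrix* is a matrix $\Lambda=\Lambda_0+\sum_a\Lambda_aa$ with coefficients over $\mathbb Q$.

**(F1)** *There is a skew field $E\supseteq S$ with a valuation $\operatorname{ord}:E\to\mathbb Z\cup\{\infty\}$ extending the order of series. The skew subfield $D$ generated by $\Sigma$ is the free skew field.*

To obtain $E$, order the free group on $\Sigma$ by exponent sum, break ties by a bi-invariant order, and take Malcev–Neumann series. The identification of $D$ is Lewin's theorem [12]. We have $\mathcal R\subseteq D$.

**(F2)** *Let a linear matrix $\Lambda$ have rank $\rho$ over $D$. For every tuple $Z=(Z_a)$ of $d\times d$ matrices over a field containing $\mathbb Q$, the matrix $\Lambda(Z)=\Lambda_0\otimes1+\sum_a\Lambda_a\otimes Z_a$ has rank at most $d\rho$. In deterministic polynomial time one can compute $\rho$ and a tuple over $\mathbb Q$ attaining equality, with $d\le\rho+1$.*

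See [9] and the main theorem of [11]. The latter is stated for square homogeneous matrices. To apply it, pad with zeros and homogenize with a new variable. Add a small integer multiple of the identity to its value $Z_0$ so that $Z_0$ is invertible and the rank is retained. Then replace $Z_a$ by $Z_aZ_0^{-1}$.

Subspaces of $D^n$ are always right subspaces of columns. Matrix rank is unchanged when passing from $D$ to $E$.

Every matrix $A$ over $\mathcal R$ has a *realization* $A=P\Lambda^{-1}Q$. Here $P,Q$ are constant and $\Lambda$ is an $m\times m$ linear matrix with invertible constant term. We call $m$ its *size*; the entries of $A$ then have rank at most $m$. The usual block constructions realize sums, products and juxtapositions, and the sizes add.

For a tuple $Z$ and a commuting variable $t$, put
$$h^Z=\sum_wh(w)\,t^{|w|}Z_w,\qquad Z_{a_1\cdots a_j}=Z_{a_1}\cdots Z_{a_j}.$$
This is a ring homomorphism on $S$, which we apply to matrices blockwise. It sends $\mathcal R$ to matrices of rational functions in $t$ with no pole at $0$.

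**Lemma 2.** *Let $A$ have a realization of size $m$ and rank $\rho$ over $D$.*

1. *For every $Z$ of dimension $d$, $\operatorname{rank}A^Z\le d\rho$.*
2. *One can compute $\rho$ and a tuple $Z$ over $\mathbb Q$ attaining equality in polynomial time, with $d\le m+\rho+1$.*
3. *If $A$ is square and $\det A^Z\neq0$, then $\det A^Z$ vanishes at $t=0$ to order at most $dm$.*

*Proof.* By Schur complements, the linear matrix $\hat A=\begin{pmatrix}\Lambda&Q\\P&0\end{pmatrix}$ has rank $m+\rho$, and $\hat A(tZ)$ has rank $dm+\operatorname{rank}A^Z$. Also $\operatorname{rank}\hat A(tZ)\ge\operatorname{rank}\hat A(Z)$. So (F2) gives parts 1 and 2. For part 3, observe that $\det\hat A(tZ)=\pm\det\Lambda(tZ)\det A^Z$ is a nonzero polynomial of degree at most $dm$. ∎

The next lemma is a quantitative version of Fliess's theorem that a power series lying in $D$ is rational [8].

**Lemma 3.** *Let $y\in S^n$ be a row. Let $H$ be an $n\times k$ matrix over $\mathcal R$ of rank $k$ such that $\beta=yH$ has entries in $\mathcal R$. If $v\in\mathcal R^n$ lies in the $D$-span of the columns of $H$, then $h=yv$ is rational. If $H,\beta,v$ have realizations of size at most $m$, then $h$ has rank at most $3gm+1$.*

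*Proof.* Choose $k$ rows of $H$ forming an invertible matrix $H_0$, and let $v_0$ consist of the same rows of $v$. Whenever $H_0^Z$ is invertible, Lemma 2(1) applied to $(H\ v)$ gives $v^Z=H^Z(H_0^Z)^{-1}v_0^Z$. Hence
$$h^Z=\beta^Z(H_0^Z)^{-1}v_0^Z .$$
By Lemma 2(2) and direct sums, $H_0^Z$ is invertible if the entries of $Z$ are independent indeterminates and $d$ is a multiple of a suitable $d_0$.

Obtain $Z'$ from such a $Z$ by adding $1$ to one entry of one matrix $Z_a$. This changes the value of an $m\times m$ linear matrix by a matrix of rank at most $m$. Since $X^{-1}-Y^{-1}=X^{-1}(Y-X)Y^{-1}$, the same holds for each of the three factors above. Therefore
$$\operatorname{rank}(h^{Z'}-h^Z)\le3m .$$
The coefficients of $t^i$ in the relevant minors are polynomials in the entries of $Z$. So the inequality holds for all $Z$ over $\mathbb Q$, and in every dimension by padding with zeros.

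Now index coordinates by two copies of $\Sigma^{\le j}$. Let $Z_b$ have entries $1$ at the positions $(bx,x)$ of the first copy and $(x,xb)$ of the second, and $0$ elsewhere. To form $Z'$, add $1$ to $Z_a$ in row $\varepsilon$ of the first copy and column $\varepsilon$ of the second. The upper right block of $h^{Z'}-h^Z$ is
$$\big(h(xax')\,t^{|x|+1+|x'|}\big)_{x,x'} .$$
As $j$ is arbitrary, for each $a$ the residuals $\partial_{xa}h$ span a space of dimension at most $3m$. ∎

## 3. Residuals of a linear system

Fix a system (1) with $e\ne0$. Put
$$G=(1-R)^{-1},\qquad B_a=L_aG,\qquad B_{a_1\cdots a_j}=B_{a_j}\cdots B_{a_1}.$$
Define $L_w$ with the same reversed order, and extend both notations linearly to polynomials. Then $B_{\lambda\mu}=B_\mu B_\lambda$, and the constant term of $B_\lambda$ is $L_\lambda$.

Equation (3) becomes
$$\partial_wy=(\partial_{w'}y)B_a+y(w^-)R_bG. \tag{4}$$
By induction on $|w|$,
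$$\partial_wf=y\,r_w+s_w,\qquad r_w=B_we,\qquad s_w=\sum_{w=xvb}y(v)R_b\,Gr_x. \tag{5}$$
In the sum, $x,v$ are words, $b$ is the last letter of $w$, and $s_\varepsilon=0$. The rational series $s_w$ accounts for derivations that end inside $w$. We extend $r$ and $s$ linearly to polynomials.

The columns $q_x=Gr_x$ satisfy
$$(1-R)q_\varepsilon=e,\qquad (1-R)q_{xa}=L_aq_x=r_{xa}.$$
Taking $x$ over the proper prefixes of $w$ gives a realization of $\binom{r_w}{s_w}$ of size $\max(1,n|w|)$. It is computable in polynomial time.

Call a subspace of $D^n$ *invariant* if every $B_a$ maps it into itself. Let
$$V=\sum_w r_wD,\qquad k=\dim V\le n .$$
Start from $W=\{\varepsilon\}$. Repeatedly add a word $wa$, with $w\in W$, if $r_{wa}$ is independent of the vectors already chosen. The final span is invariant and contains $e$. So $W$ is prefix-closed and $(r_w)_{w\in W}$ is a basis of $V$. By Lemma 2 this takes polynomial time.

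## 4. Proof of Theorem A

Let $M$ be the matrix with columns $\binom{r_w}{s_w}$ for $w\in W\cup W\Sigma$.

**Proposition 4.** *We have $f=0$ if and only if $f$ vanishes on $W$ and $M$ has rank $k$.*

*Proof.* Suppose $f=0$. By (5), the last row of $M$ is a left $E$-linear combination of the first $n$ rows, which have rank $k$.

Conversely, assume the two conditions. The columns indexed by $W$ then span the column space of $M$. So there is a right $D$-linear map $\varphi:V\to D$ with $\varphi(r_w)=s_w$ for all $w\in W\cup W\Sigma$. Define
$$\Delta:V\to E,\qquad \Delta(v)=yv+\varphi(v).$$
Then $\Delta(r_w)=\partial_wf$ for these $w$.

For $w\in W$ we have $f(w)=0$, so $\partial_wf=\sum_aa\,\partial_{wa}f$. Thus
$$\Delta(v)=\sum_aa\,\Delta(B_av) \tag{6}$$
holds on a basis of $V$. Both sides are right $D$-linear, so it holds on all of $V$.

Extend $\Delta$ linearly to $D^n$ and write $\Delta(v)=\delta v$ with a row $\delta\in E^n$. Iterating (6) gives, for every $j$,
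$$f=\Delta(e)=\sum_{|w|=j}w\,\delta\,r_w .$$
The entries of $r_w$ are power series, so $\operatorname{ord}f\ge j+\min_i\operatorname{ord}\delta_i$ for every $j$. Hence $f=0$. ∎

By Lemma 2, this criterion can be checked in polynomial time.

**The length bound.** Suppose $m=\operatorname{ord}f$ is finite and $m\geq n$. Then $f$ vanishes on $W$, so $M$ has rank $k+1$. Choose $w_0\in W\Sigma$ such that the columns indexed by $W\cup\{w_0\}$ are independent. Write this submatrix as $\binom Hs$, where $s$ is its last row. Choose $k$ independent rows $H_0$ of $H$. Then $A=\binom{H_0}s$ is invertible over $D$.

Since $W$ is prefix-closed, the lengths of the indexing words sum to at most $k(k+1)/2$. So $A$ has a realization of size at most $1+nk(k+1)/2$.

Choose $Z$ with $\det A^Z\ne0$. The matrix $H_0^Z$ has rank $dk$, and $H^Z$ has rank at most $dk$, so their row spaces agree. Adding $(yH)^Z$ to the last block row of $A^Z$ therefore preserves the determinant. By (5), the new block row consists of blocks $(\partial_wf)^Z$ with $|w|\le k$, all divisible by $t^{m-k}$. Lemma 2(3) gives
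$$m\le k+1+nk(k+1)/2<(n+1)^3 .$$

**Finding a word.** The homogeneous parts of $y$ satisfy $y_0=c$ and $y_j=\sum_aa\,y_{j-1}L_a+y_{j-1}R$. So the homogeneous part $f_j$ has a system of dimension $n(j+1)$. Find the least $j$ with $f_j\ne0$. Then extend a word $w$ letter by letter, keeping $\partial_wf_j\ne0$, until $|w|=j$.

Applying these results to the difference of two systems completes the proof. ∎

## 5. Pumping one loop

If pumping a loop produces only finitely many independent residuals, then they satisfy a recurrence that can be written down in advance.

**Lemma 5.** *Given a system for $f$ and a nonempty word $u$, one can compute in polynomial time a monic polynomial $p\in\mathbb Q[X]$ of degree $n|u|+n^2$ such that*
$$\dim\operatorname{span}\{\partial_{u^j}f:j\ge0\}<\infty\iff\partial_{p(u)}f=0 .$$

*Proof.* Write $u=u_0\cdots u_{\ell-1}$, with indices modulo $\ell$. Let $v_{i,m}$ be the factor of $uuu\cdots$ of length $m$ starting at position $i$. By (2),
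$$y(v_{i,m+1})=y(v_{i+1,m})L_{u_i}+y(v_{i,m})R_{u_{i+m}} .$$
So the rows $\eta_m=(y(v_{i,m}))_{0\le i<\ell}\in\mathbb Q^{n\ell}$ satisfy $\eta_{m+1}=\eta_mT_m$, where $T_m$ depends only on $m\bmod\ell$.

Let $\chi$ be the characteristic polynomial of $T_0\cdots T_{\ell-1}$, and $\pi$ that of $L_u$. Set $p=\chi\pi^n$. The implication from right to left is immediate. For the converse, assume the span is finite-dimensional.

Put $Y_j=\partial_{u^j}y$. Applying (4) $\ell$ times gives
$$Y_{j+1}=Y_jB_u+\sum_{i=0}^{\ell-1}y(v_{i,\;j\ell+\ell-1-i})\,R_{u_{\ell-1}}G\,B_{u_0\cdots u_{i-1}} .$$
By Cayley–Hamilton, each sequence $j\mapsto\eta_{j\ell+i}$ satisfies the recurrence with characteristic polynomial $\chi$. Applying this recurrence removes the sum. Thus the rows $Y'_j=\partial_{u^j\chi(u)}y$ satisfy $Y'_{j+1}=Y'_jB_u$.

With $N=\pi(B_u)$, it follows that
$$h_j:=\partial_{\chi(u)\pi(u)^j}f=Y_0'N^je .$$
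The constant term of $N$ is $\pi(L_u)=0$, so $\operatorname{ord}h_j\ge j$. The $h_j$ lie in a finite-dimensional space, whose nonzero elements have bounded order. Hence $h_j=0$ for all large $j$.

Finally, consider the subspaces $F_j=\sum_{i\ge j}N^ieD$ of $D^n$. They decrease and satisfy $F_{j+1}=NF_j$, so they are constant from $j=n$ on. The row $Y_0'$ annihilates $F_j$ for large $j$. It therefore annihilates $F_n$, and $\partial_{p(u)}f=h_n=0$. ∎

## 6. Polynomially many loops suffice

### Choosing the loops

Let
$$I=\{\lambda\in\mathbb Q\langle\Sigma\rangle:L_\lambda=0\}.$$
This is a two-sided ideal of codimension at most $n^2$. Compute a suffix-closed set $C$ of words forming a basis modulo $I$. For each $a\in\Sigma$ and $x\in C$, subtract from $ax$ its expansion in this basis. The resulting set $\Theta$ generates $I$ as a left ideal, because these relations reduce every word to the span of $C$. It has at most $gn^2$ elements, each of degree at most $n^2$ and with at most $n^2+1$ terms.

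Define invariant subspaces by
$$V_0=V,\qquad V_{j+1}=\sum_{\lambda\in I}B_\lambda V_j=\sum_{\theta\in\Theta}B_\theta V_j .$$
The two sums agree because $B_{\mu\theta}=B_\theta B_\mu$ and $V_j$ is invariant. The sequence decreases, and is constant once two consecutive terms agree. So $V_n=V_{n+1}$. Let $\rho=\dim V_n$.

Starting from the basis $(r_w)_{w\in W}$, select a basis of each $V_{j+1}$ among the vectors $B_\theta h$, with $h$ in the basis of $V_j$. Each step adds only $n^{O(1)}$ to the realization size of a vector, so this takes polynomial time. Let $H$ and $H'$ be the basis matrices obtained for $V_n$ and $V_{n+1}$.

If $\rho=0$, put $\mathcal U=\varnothing$. Otherwise apply Lemma 2(2) to $\operatorname{diag}(H,H')$. This gives a tuple $Z$, of dimension $d=n^{O(1)}$, for which both $H^Z$ and $H'^Z$ have rank $d\rho$.

Let $\mathsf V\subseteq\mathbb Q(t)^{nd}$ be the column space of $H^Z$. By Lemma 2(1), it contains the columns of $v^Z$ for every $v\in V_n\cap\mathcal R^n$. Hence it is invariant under every $B_a^Z$ and is also the column space of $H'^Z$. Consequently
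$$\mathsf V=\sum_{\lambda\in I}B_\lambda^Z\,\mathsf V. \tag{7}$$

Finally, compute a prefix-closed set $\mathcal U$ such that the pairs $(B_u^Z,L_u)$, $u\in\mathcal U$, form a basis of the $\mathbb Q(t)$-span of all pairs $(B_w^Z,L_w)$. The procedure used for $W$ does this. Both $|\mathcal U|$ and the lengths of its words are at most $(nd)^2+n^2$. The entries of $B_u^Z$ have the common denominator $\det(1-R^Z)^{|u|}$, with numerators of polynomial degree and bit length. So the linear algebra over $\mathbb Q(t)$ takes polynomial time.

### Sufficiency

**Proposition 6.** *Suppose that for every $x\in W$ and every nonempty $u\in\mathcal U$ there is a nonzero $p_{x,u}\in\mathbb Q[X]$ with $\partial_{x\,p_{x,u}(u)}f=0$. Then $f$ is rational.*

*Proof.* Let $J$ be the right ideal generated by the polynomials $x\,p_{x,u}(u)$, and let $V'=\sum_{\mu\in J}r_\mu D$. This subspace is invariant. For $\mu\in J$ we have $\partial_\mu f=0$, so by (5)
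$$y\,r_\mu=-s_\mu\in\mathcal R. \tag{8}$$
Put $p_u=\prod_{x\in W}p_{x,u}$. Since $p_u(B_u)r_x=r_{x\,p_u(u)}$, we have $p_u(B_u)V\subseteq V'$.

*Step 1: $V_n\subseteq V'$.* We may assume $\rho>0$. Let
$$\mathsf V'=\sum_{w\in\Sigma^*}\ \sum_{u\in\mathcal U\setminus\{\varepsilon\}}B_w^Z\,p_u(B_u^Z)\,\mathsf V\ \subseteq\ \mathsf V .$$
This subspace is invariant under every $B_a^Z$. Let $\tau(\lambda)$ be the trace of $B_\lambda^Z$ on $\mathsf V/\mathsf V'$.

For nonempty $u\in\mathcal U$, the polynomial $p_u$ annihilates $B_u^Z$ on this quotient. So $\tau(u)$ is algebraic over $\mathbb Q$. It lies in $\mathbb Q(t)$, and is therefore constant. Clearly $\tau(\varepsilon)$ is constant too.

Let $O$ be the ring of rational functions with no pole at $0$. It is a principal ideal domain, so $O^{nd}$ has a basis adapted to the saturated submodules $\mathsf V'\cap O^{nd}\subseteq\mathsf V\cap O^{nd}$. Let $\Pi$ be the projection onto the basis vectors representing $\mathsf V/\mathsf V'$. Then $\Pi$ is a matrix over $O$, and $\tau(\lambda)=\operatorname{tr}(\Pi B_\lambda^Z)$. Therefore
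$$\tau(\lambda)-\tau(\lambda)|_{t=0}=\operatorname{tr}(\Pi B_\lambda^Z)-\operatorname{tr}\big(\Pi(0)(L_\lambda\otimes1)\big).$$
The right side is a $\mathbb Q(t)$-linear function of the pair $(B_\lambda^Z,L_\lambda)$. It vanishes for $\lambda\in\mathcal U$, hence for every $\lambda$. In particular, $\tau(\lambda)=0$ for all $\lambda\in I$.

The operators induced by $I$ on $\mathsf V/\mathsf V'$ thus span an algebra in which every element has trace zero. In characteristic zero such a matrix algebra is nil, hence nilpotent. By (7), the images of its elements span $\mathsf V/\mathsf V'$. Hence $\mathsf V'=\mathsf V$.

It follows that finitely many matrices $B_w\,p_u(B_u)H$, placed side by side, form a matrix $A$ with $\operatorname{rank}A^Z=d\rho$. By Lemma 2(1), $A$ has rank at least $\rho$ over $D$. Its columns lie in $V_n\cap V'$, which proves Step 1.

*Step 2: $\partial_\lambda f$ is rational for $\lambda\in I^n$.* For such $\lambda$ we have $r_\lambda\in V_n\subseteq V'$. Choose a basis of $V'$ among the $r_\mu$ with $\mu\in J$. By (8) and Lemma 3, $yr_\lambda$ is rational. Hence so is $\partial_\lambda f=yr_\lambda+s_\lambda$.

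*Step 3: $f$ is rational.* Reverse the construction of $C$ and $\Theta$. This gives a prefix-closed basis $C'$ and generators $\Theta'$ of $I$ as a right ideal, with the same size bounds. Iterating $\mathbb Q\langle\Sigma\rangle=\operatorname{span}C'+\Theta'\,\mathbb Q\langle\Sigma\rangle$ gives
$$\mathbb Q\langle\Sigma\rangle=\sum_{j<n}\operatorname{span}(\Theta'^{\,j}C')+\sum_{\lambda\in\Theta'^{\,n}}\lambda\,\mathbb Q\langle\Sigma\rangle .$$
Hence
$$\operatorname{rank}f\le n^2\sum_{j<n}(gn^2)^j+\sum_{\lambda\in\Theta'^{\,n}}\operatorname{rank}\partial_\lambda f, \tag{9}$$
which is finite by Step 2. ∎

### Proof of Theorem B

If $e=0$ there is nothing to prove. Otherwise the algorithm is as follows.

1. Compute $W$ and $\mathcal U$.
2. For each $x\in W$ and each nonempty $u\in\mathcal U$, compute a system for $\partial_xf$. Apply Lemma 5 to it to obtain $p_{x,u}$.
3. Test whether $\partial_{x\,p_{x,u}(u)}f=0$, using Lemma 1 and Theorem A.

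This takes polynomial time. If a test fails, Lemma 5 shows that the residuals $\partial_{xu^j}f$ span an infinite-dimensional space, so $f$ is not rational. If every test succeeds, $f$ is rational by Proposition 6.

It remains to bound (9). The space $V'$ is the invariant closure of the vectors $r_{x\,p_{x,u}(u)}$. So it has a basis of vectors $r_\mu$ with $\mu=x\,p_{x,u}(u)\,w$ and $|w|<n$. These $r_\mu$ and the corresponding $s_\mu$ have realizations of size $n^{O(1)}$. So does $r_\lambda=B_{\theta_n}\cdots B_{\theta_1}e$ for $\lambda=\theta_1\cdots\theta_n\in\Theta'^{\,n}$. Lemma 3 therefore bounds the rank of $yr_\lambda$ by $g\,n^{O(1)}$.

Such a $\lambda$ has at most $(n^2+1)^n$ terms, each of length at most $n^3$. So $s_\lambda$ has rank at most $n^4(n^2+1)^n$. Substituting in (9) gives $\operatorname{rank}f\le(2gn)^{O(n)}$. ∎

## 7. Consequences

**Corollary 7.** *An unambiguous linear language $X$ is nonregular if and only if there are words $x,u$ for which the quotients $(xu^j)^{-1}X$, $j\geq 0$, are pairwise distinct. In particular, $X$ is regular if and only if every element of its syntactic monoid has finitely many distinct powers.*

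*Proof.* If two of these quotients coincide, the sequence is eventually periodic and spans a finite-dimensional space. Now apply Theorem B. ∎

**Corollary 8.** *If an unambiguous linear grammar generates a regular language, its minimal deterministic automaton has at most $2^{(2gn)^{O(n)}}$ states. Doubly exponential growth is unavoidable.*

*Proof.* The upper bound follows from the rank bound. For the lower bound we use an addressing construction in the style of Meyer and Fischer [14]. Over the alphabet $\{0,1,\diamond,\#_1,\dots,\#_k\}$, take the start symbol $A_k$ and, for $1\le i\le k$, the rules
$$A_i\to A_{i-1}0\mid C_i1,\qquad C_i\to\#_iA_{i-1}\mid aC_i\quad(a\ne\#_i,\diamond),$$
$$A_0\to1F,\qquad F\to\diamond\mid aF\quad(a\neq\diamond).$$
Here $n,g=O(k)$. Every generated word has the form $z\diamond\alpha$ with $\alpha\in\{0,1\}^k$. The word $\alpha$ determines the choices at the $A_i$, and $z$ determines the others. So the grammar is unambiguous. For each fixed $\alpha$ the admissible $z$ form a regular set, so the language is regular.

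Encode a complete binary tree of height $i$ with $0/1$ leaves recursively as $z_0\#_iz_1$, where $z_0,z_1$ encode its subtrees and a leaf is encoded by its label. Suppose $z$ encodes a tree of height $k$. Then $z\diamond\alpha$ is generated exactly when the leaf addressed by the reversal of $\alpha$ has label $1$. This gives $2^{2^k}$ distinct quotients. ∎

**Corollary 9.** *Equivalence and regularity are in P for unambiguous one-turn pushdown automata, and in particular for deterministic ones. Recognizability is in P for relations given by unambiguous two-tape automata.*

*Proof.* The usual conversion of a one-turn automaton to a linear grammar pairs each push with its matching pop. It takes polynomial time and preserves unambiguity.

An unambiguous two-tape automaton for a relation $T$ gives an unambiguous linear grammar for $\{x\,\#\,v^{\mathrm{rev}}:(x,v)\in T\}$. This language is regular exactly when $T$ is recognizable, that is, a finite union of products of regular languages (compare [4]). ∎

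For one turn, this improves the coNP bound of [17] and the doubly exponential bound of [20], while dropping determinism. It also extends the binary recognizability test of [3] from deterministic to unambiguous automata. Finally, hairpin completions have unambiguous linear grammars of polynomial size [7], so Theorem B contains their polynomial-time regularity test, although with a larger exponent.
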